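\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\bE}{\ensuremath{\mathbf{E}}}
\newcommand{\cB}{\ensuremath{\mathcal B}}
\newcommand{\cL}{\ensuremath{\mathcal L}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{A polynomial bound for two-coloring non-uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A hypergraph is two-colorable if a random coloring has fewer than one monochromatic edge in expectation. Erd\H{o}s asked in 1963 how far this threshold can be raised when all edges have at least $n$ vertices. For edges of size exactly $n$, polynomial bounds have been known since the 1970s. For edges of arbitrary sizes, Beck (1978) obtained $\Omega(\log^* n)$, and Duraj, Gutowski \& Kozik (2018) obtained $\Omega(\log n)$.

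In this work, we raise the non-uniform bound to $n^{1/22}$. Since the threshold is $O(n^2)$, its growth rate is polynomial.

We deduce this from a stronger statement about distributions. Under the same hypothesis, there is a random proper coloring in which every vertex set, however large, is monochromatic with probability at most $1+o(1)$ times its probability in a uniformly random coloring. One step of the construction loosely resembles an idea from Harris's analysis of the Moser-Tardos distribution, in which each variable is charged for a single witness among the bad-events that contain it.
\end{abstract}

\section{Introduction}
A hypergraph $H$ is \emph{two-colorable}, or has \emph{Property B}, if its vertices can be given two colors so that no edge is monochromatic. In a uniformly random coloring, the expected number of monochromatic edges is
$$
q(H) = \sum_{e \in H} 2^{1 - |e|}.
$$
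Let $g(n)$ be the infimum of $q(H)$ over all finite hypergraphs which are not two-colorable and whose edges have at least $n$ vertices. The union bound gives $g(n) \geq 1$, and a construction of Erd\H{o}s \cite{erdos64} gives $g(n) = O(n^2)$. Determining the growth of $g$ is a problem of Erd\H{o}s \cite{erdos63} and of Erd\H{o}s \& Lov\'{a}sz \cite{erdos-lovasz}.

When all edges have the same size $n$, Beck \cite{beck} showed that $q(H) \leq n^{1/3 - o(1)}$ suffices for two-colorability, and Radhakrishnan \& Srinivasan \cite{rs00} improved this to $c \sqrt{n / \log n}$. Much less is known when the sizes vary. Beck \cite{beck} proved that $g(n) = \Omega(\log^* n)$. To our knowledge, the strongest bound so far is the following; a second proof appears in \cite{rs21}.
\begin{proposition}[\cite{dgk}]
\label{dgk-prop}
We have $g(n) = \Omega(\log n)$.
\end{proposition}

The difficulty is one of distortion. Repairing the short edges changes the distribution of the coloring. The change at any one vertex is slight, but a long edge can accumulate it over an enormous number of vertices. Roughly speaking, the recoloring arguments allow the probability of a long monochromatic edge to grow by a factor exponential in $q(H)$, and so they stop at $q(H) = O(\log n)$.

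Distortion of this kind has been studied closely for the Lov\'{a}sz Local Lemma (LLL). Haeupler, Saha \& Srinivasan \cite{hss} bounded it for two distributions: the product measure conditioned on avoiding the bad-events, and the output of the Moser-Tardos (MT) algorithm \cite{moser-tardos}. Harris \cite{harris} then proved better bounds for the second distribution than are known for the first. Here is one of them.
\begin{proposition}[\cite{harris}]
\label{harris-prop}
Suppose that each bad-event has probability at most $p$ and shares variables with at most $d$ bad-events (itself included), where $e p d \leq 1$. Let $A$ be an event determined by one variable, and let $B_1, \dots, B_m$ be the bad-events involving that variable. Then the output of the MT algorithm satisfies $A$ with probability at most
$$
\Pr(A) \bigl( 1 + e^{e p d} \Pr(B_1 \cup \dots \cup B_m) \bigr).
$$
\end{proposition}

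The earlier bounds have a sum over the $B_j$ in place of the union. Harris removes the sum by charging the variable for only one \emph{witness}, namely the first of the $B_j$ which applies. The total charge is then a probability, no matter how heavily the $B_j$ overlap.

In this paper, a loosely similar accounting appears for Property B. Like Harris, we look for a distribution which is better behaved than the conditioned one. Each vertex has a unit budget of negative correlation with other vertices, and it spends the budget on one witness edge. This is enough to eliminate the short edges with essentially no distortion of the long ones.

\subsection{Outline and results}
A \emph{coloring} of a finite set $V$ is a vector $\chi \in \{-1,1\}^V$. A \emph{monochromatic event} is a pair $E = (e,s)$ with $\emptyset \neq e \subseteq V$ and $s \in \{-1,1\}$; it holds if $\chi_v = s$ for all $v \in e$. We call $s$ the \emph{sign} of $E$, and we write $v \in E$ and $|E|$ for $v \in e$ and $|e|$. Our main result is the following.

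\begin{theorem}
\label{dist-thm}
For every $\epsilon \in (0,1]$ there is an integer $n_0$ with the following property. Let $n \geq n_0$, and let $\cB$ be a set of monochromatic events, each with at least $n$ vertices, such that
$$
\sum_{B \in \cB} 2^{-|B|} \leq n^{1/22}.
$$
Then there is a random coloring which always avoids $\cB$, and in which every monochromatic event $E$ has probability at most $(1+\epsilon) 2^{-|E|}$.
\end{theorem}

\begin{theorem}
\label{main-thm}
If $n$ is sufficiently large, every edge of $H$ has at least $n$ vertices, and $q(H) \leq n^{1/22}$, then $H$ is two-colorable. In particular, $\log g(n) = \Theta(\log n)$.
\end{theorem}

In Section~\ref{background-sec}, we introduce fractional colorings and an operator $\cL$ which describes a small random move from a fractional coloring. No stochastic calculus is needed: we only use that no move can decrease a function at its minimum.

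In Section~\ref{witness-sec}, we choose the correlations of this move by letting each vertex select a witness. The probability of a bad-event then decreases at a rate governed by how much it overlaps other bad-events.

In Section~\ref{overlap-sec}, we show that this decrease pays for all the harm caused by the overlaps. The outcome is a potential function which decays at a fixed exponential rate, whatever the sizes of the bad-events.

In Section~\ref{dist-sec}, we prove Theorem~\ref{dist-thm}. The choice of a starting point for the argument is deferred to Appendix~\ref{start-app}.

In Section~\ref{app-sec}, we derive Theorem~\ref{main-thm} and a concentration bound.

\subsection{Comparison with other coloring and rounding results}
Neither conditioning nor the MT algorithm can give Theorem~\ref{dist-thm}. Let $k = n^{1/22}$, and let $\cB$ consist of $m = \lfloor k 2^n \rfloor$ disjoint events of size $n$ and sign $-1$. Let $E$ have sign $+1$ and contain one vertex from each of them. The two distributions coincide here, and they give $E$ probability $(1 - 2^{-n})^{-m} 2^{-|E|}$, which is about $e^k 2^{-|E|}$. Unlike the one behind Proposition~\ref{harris-prop}, our witness is chosen at random in proportion to its weight, not by a fixed order, and there is no resampling.

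Polynomial bounds for non-uniform hypergraphs were known under restrictions on the overlaps. For example, Shabanov \cite{shabanov} showed that $q(H) \leq c \sqrt{n}$ suffices if any two edges share at most one vertex. Theorem~\ref{main-thm} has no such restriction. On the other hand, we do not reach the exponent $1/2$, and for uniform hypergraphs Theorem~\ref{main-thm} is weaker than \cite{rs00}. The true exponent remains open. Our proof is also existential; we do not claim an efficient algorithm.

Several ingredients are borrowed. Tracking the conditional expectation of the number of monochromatic edges goes back to Erd\H{o}s \& Selfridge \cite{erdos-selfridge}. Counting pairs of edges which share a late vertex is central to \cite{rs00, cherkashin-kozik}. Negatively correlated moves come from pipage rounding \cite{ageev, srinivasan}, and random walks in the cube with an adaptively chosen covariance come from discrepancy theory \cite{bansal, lovett-meka}.

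\section{Background on fractional colorings}
\label{background-sec}
From now on we fix $\epsilon$ and $\cB$ as in Theorem~\ref{dist-thm}, and we assume that $n$ is large in terms of $\epsilon$. The members of $\cB$ are the \emph{bad-events}.

A \emph{fractional coloring} is a point $x \in [-1,1]^V$. A vertex $v$ is \emph{free} if $|x_v| < 1$, and $F = F(x)$ denotes the set of free vertices. The \emph{face} of $x$ is the set of points which have the same free vertices as $x$ and agree with $x$ on all other vertices. For $v \in F$, we let $x^v$ be the random point obtained by rounding $x_v$ to $\pm 1$ with probabilities $(1 \pm x_v)/2$.

The \emph{weight} of a monochromatic event $E$ of sign $s$ is
$$
w_E(x) = \prod_{v \in E} \frac{1 + s x_v}{2}.
$$
This is the probability of $E$ if all free vertices are rounded independently.

We call a symmetric matrix $R$ indexed by $F$ \emph{admissible} if it has zero diagonal, its entries are non-negative, and $I - R$ is positive semidefinite. Given $x$, an admissible $R$, and a function $f$ on the cube which is smooth on the face of $x$, we define
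\begin{equation}
\label{L-def}
\cL f = \frac12 \sum_{v \in F} \partial_v^2 f(x) \;-\; \frac12 \sum_{\substack{v, v' \in F \\ v \neq v'}} R_{v v'} \, \partial_v \partial_{v'} f(x) \;+\; \frac54 \sum_{v \in F} \bigl( \bE f(x^v) - f(x) \bigr).
\end{equation}
Informally, the free coordinates perform a Brownian motion with covariance $I - R$, and each of them is also rounded at rate $5/4$. We refer to the middle term of (\ref{L-def}), with its minus sign, as the \emph{correlation term}.

\begin{proposition}
\label{min-prop}
If $f$ is smooth on the face of $x$ and attains its minimum over the cube at $x$, then $\cL f \geq 0$.
\end{proposition}
\begin{proof}
The Hessian $D$ of $f$ in the free coordinates is positive semidefinite. The first two terms of (\ref{L-def}) add up to $\frac12 \operatorname{tr}((I-R) D) \geq 0$. The last term is non-negative by minimality.
\end{proof}

\begin{proposition}
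\label{product-prop}
Suppose that $f = \prod_{v \in F} h_v(x_v)$ on the face of $x$, where the functions $h_v$ are smooth and non-negative, and are either all non-decreasing or all non-increasing. Then the correlation term of $\cL f$ is at most zero. In particular, $\cL w_E \leq 0$ for every monochromatic event $E$.
\end{proposition}
\begin{proof}
All mixed derivatives $\partial_v \partial_{v'} f$ with $v \neq v'$ are non-negative, as are the entries of $R$. Since $w_E$ is multilinear, the other two terms of $\cL w_E$ vanish.
\end{proof}

We will need to know that bad-events do not run out of free vertices too soon. Define
$$
\beta = \frac{3 \ln n}{n}, \qquad \lambda = \frac54 + \frac{\pi^2}{8}, \qquad t_1 = \frac{1}{\lambda} \ln \frac{1}{2 \beta}.
$$
For $0 \leq t \leq t_1$, let
$$
h_t(y) = \frac{1+y}{2} - \frac{\beta e^{\lambda t}}{2} \cos \frac{\pi y}{2}, \qquad \qquad Y_t(x) = \sum_{B \in \cB} \prod_{v \in B} h_t(s_B x_v),
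$$
where $s_B$ is the sign of $B$. Note that $h_t(-1) = 0$ and $h_t(1) = 1$. As $\beta e^{\lambda t} \leq 1/2$, we have $h_t' \geq 1/2 - \pi/8 > 0$. So $h_t$ is increasing and non-negative on $[-1,1]$.

\begin{proposition}
\label{Y-prop}
For any $x$, any admissible $R$ and any $t \in [0,t_1]$, we have $\partial_t Y_t + \cL Y_t \leq 0$.
\end{proposition}
\begin{proof}
Consider the summand for a single $B$. Its correlation term is at most zero by Proposition~\ref{product-prop}. The other terms act on one factor $h_t(y)$ at a time, where $y = s_B x_v$. If $v$ is not free, then $\partial_t h_t(y) = 0$. If $v$ is free, then rounding gives the factor expected value $(1+y)/2$, and
\[
\partial_t h_t(y) + \frac12 h_t''(y) + \frac54 \Bigl( \frac{1+y}{2} - h_t(y) \Bigr) = \Bigl( -\lambda + \frac{\pi^2}{8} + \frac54 \Bigr) \frac{\beta e^{\lambda t}}{2} \cos \frac{\pi y}{2} = 0. \qedhere
\]
\end{proof}

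\section{One witness per vertex}
\label{witness-sec}
We now choose the matrix $R$ at a given point $x$. A bad-event $B$ is \emph{active} if $w_B > 0$ and $B$ has a free vertex. Let $\mathcal A^s$ be the set of active bad-events of sign $s$. For $B \in \mathcal A^s$, define the vector $u_B \in \mathbb R^F$ by
$$
u_B(v) = \begin{cases} 1/(1 + s x_v) & \text{if $v \in B$,} \\ 0 & \text{otherwise.} \end{cases}
$$
Thus $\partial_v w_B = s \, w_B u_B(v)$. We define the \emph{load} of a free vertex $v$ in sign $s$, and the \emph{neighborhood weight} of $B \in \mathcal A^s$, as
$$
L_v^s = \sum_{B \in \mathcal A^s} w_B u_B(v), \qquad \qquad S_B = \sum_{v \in F} u_B(v) L_v^s.
$$
For any free $v \in B$ we have $L_v^s \geq w_B u_B(v) > 0$ and $u_B(v) > 1/2$. Hence
\begin{equation}
\label{S-lower}
S_B \geq w_B u_B(v)^2 \geq w_B / 4 > 0.
\end{equation}

When the free coordinates are zero, $L^s_v$ is the sum of the probabilities of the bad-events of sign $s$ through $v$. This is the type of sum which Proposition~\ref{harris-prop} avoids. We avoid it in the same spirit: for each sign, the vertex $v$ selects one of these bad-events as its witness, choosing $B$ with probability
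$$
p_v(B) = w_B u_B(v) / L_v^s.
$$
Each bad-event then pools the budgets it receives to make its vertices negatively correlated. Formally, we set
$$
M^s = \sum_{B \in \mathcal A^s} \frac{w_B}{S_B} \, u_B u_B^{\top},
$$
and we let $R$ be the matrix $\frac12 (M^{1} + M^{-1})$ with its diagonal replaced by zero. (Here $\pm 1$ are superscripts, not powers.)

\begin{proposition}
\label{admissible-prop}
The matrix $R$ is admissible.
\end{proposition}
\begin{proof}
Its entries are clearly non-negative. For $z \in \mathbb R^F$ and $B \in \mathcal A^s$, the Cauchy-Schwarz inequality gives
$$
\frac{w_B}{S_B} \langle u_B, z \rangle^2 \leq \frac{w_B}{S_B} \Bigl( \sum_{v \in B \cap F} u_B(v) L_v^s \Bigr) \Bigl( \sum_{v \in B \cap F} \frac{u_B(v) z_v^2}{L_v^s} \Bigr) = \sum_{v \in B \cap F} p_v(B) z_v^2.
$$
Each vertex has at most one witness of sign $s$, that is, $\sum_{B \in \mathcal A^s : v \in B} p_v(B) \leq 1$. Summing over $B$ therefore gives $z^{\top} M^s z \leq \|z\|^2$. So $I - \frac12 (M^1 + M^{-1})$ is positive semidefinite, and $I - R$ is obtained from it by adding a non-negative diagonal matrix.
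\end{proof}

For the rest of the paper, $\cL$ is always evaluated with this choice of $R$. For $B, B' \in \mathcal A^s$, possibly equal, we measure their overlap by
$$
X_{B B'} = \sum_{\substack{v, v' \in F \\ v \neq v'}} u_B(v) u_{B'}(v) \, u_B(v') u_{B'}(v').
$$
This is symmetric and non-negative, and it vanishes unless $B$ and $B'$ share at least two free vertices.

\begin{proposition}
\label{kill-prop}
For $B \in \mathcal A^s$ we have $\displaystyle \cL w_B \leq -\frac14 \sum_{B' \in \mathcal A^s} \frac{w_B w_{B'} X_{B B'}}{S_{B'}}$.
\end{proposition}
\begin{proof}
By multilinearity, $\cL w_B = -\frac12 w_B \sum_{v \neq v'} R_{v v'} u_B(v) u_B(v')$. Now use $R_{v v'} \geq \frac12 M^s_{v v'}$ and substitute the definition of $M^s$.
\end{proof}

\section{Overlapping bad-events}
\label{overlap-sec}
Neighborhood weights tend to shrink as vertices stop being free. Overlaps work against this: a move which raises the weight of $B$ also raises the weights of the bad-events overlapping $B$. In this section we show that Proposition~\ref{kill-prop} compensates for this effect.

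For a bad-event $B$ of sign $s$ and a vertex $v \in B$, define
$$
w_{B,v} = \frac12 \prod_{v' \in B - v} \frac{1 + s x_{v'}}{2}, \qquad \qquad P_B = \sum_{\substack{B' \in \cB \\ s_{B'} = s}} \; \sum_{v \in B \cap B' \cap F(x)} w_{B,v} \, w_{B',v}.
$$
If $B$ is active and $v \in B$ is free, then $w_{B,v} = w_B u_B(v)$. If $w_B = 0$, then the vanishing factor belongs to a vertex which is not free, so $w_{B,v} = 0$ for all free $v \in B$. Consequently $P_B = w_B S_B$ when $B$ is active, and $P_B = 0$ otherwise. Our potential function is
$$
T = \sum_{B \in \cB} T_B, \qquad \text{where } T_B = w_B^{0.9} P_B^{0.1}.
$$
So $T_B = w_B S_B^{0.1} > 0$ when $B$ is active, and $T_B = 0$ otherwise.

The set of active bad-events is constant on each face, so $T_B$ is smooth on each face. Each summand of $P_B$ is a non-negative polynomial times the indicator of the relatively open set $\{ |x_v| < 1 \}$. Hence $P_B$ and $T_B$ are bounded and lower semicontinuous on the cube. Note also that a bad-event which is inactive at $x$ remains inactive at every $x^v$.

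\begin{proposition}
\label{P-prop}
For $B \in \mathcal A^s$ we have $\displaystyle \cL P_B \leq -\frac54 P_B + \frac94 \sum_{B' \in \mathcal A^s} w_B w_{B'} X_{B B'}$.
\end{proposition}
\begin{proof}
Summands of $P_B$ with $B'$ inactive, or with $v$ not free, vanish at all points used in (\ref{L-def}). So fix $B' \in \mathcal A^s$ and $v \in B \cap B' \cap F$, and let $f$ be the corresponding summand. At $x$ it has value $f = w_B w_{B'} u_B(v) u_{B'}(v)$.

The correlation term of $\cL f$ is at most zero by Proposition~\ref{product-prop}. We go through the contribution of each free vertex $v'$ to the other two terms.
\begin{enumerate}
\item Suppose $v' = v$. The function $f$ does not depend on $x_v$ within the face, and it drops to zero when $v$ is rounded. The contribution is $-\frac54 f$.
\item Suppose $v' \notin B \cap B'$. Then $f$ is affine in $x_{v'}$, and the contribution is zero.
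\item Suppose $v' \in B \cap B'$ and $v' \neq v$. Then $f$ is proportional to $(1+y)^2$, where $y = s x_{v'}$. So $\frac12 \partial_{v'}^2 f = f/(1+y)^2$ and
$$
\bE f(x^{v'}) - f = \Bigl( \frac{2}{1+y} - 1 \Bigr) f = \frac{1 - y^2}{(1+y)^2} f \leq \frac{f}{(1+y)^2}.
$$
The contribution is at most $\frac94 f \, u_B(v') u_{B'}(v')$.
\end{enumerate}
Summing over $v'$, $v$ and $B'$ gives the claim.
\end{proof}

The following inequality is the core of the proof. It does not involve the sizes of the bad-events.
\begin{theorem}
\label{T-thm}
At every point of the cube, we have $\cL T \leq -T/8$.
\end{theorem}
\begin{proof}
Inactive bad-events contribute nothing to either side. Let $B \in \mathcal A^s$, and regard $S_B$ as the constant $S_B(x)$. By the weighted AM-GM inequality, the function
$$
0.9 \, S_B^{0.1} \, w_B + 0.1 \, S_B^{-0.9} \, P_B - T_B
$$
is non-negative on the whole cube, and it vanishes at $x$. We apply Proposition~\ref{min-prop} to it, followed by Propositions~\ref{kill-prop} and \ref{P-prop}:
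\begin{align*}
\cL T_B &\leq 0.9 \, S_B^{0.1} \, \cL w_B + 0.1 \, S_B^{-0.9} \, \cL P_B \\
&\leq -\frac{T_B}{8} + \frac{9}{40} \sum_{B' \in \mathcal A^s} w_B w_{B'} X_{B B'} \Bigl( \frac{S_B^{0.1}}{S_B} - \frac{S_B^{0.1}}{S_{B'}} \Bigr).
\end{align*}
Now sum over $B \in \mathcal A^s$. The terms with $B' = B$ vanish. For $B \neq B'$, the terms for $(B,B')$ and $(B',B)$ add up to
\[
\frac{9}{40} \, w_B w_{B'} X_{B B'} \bigl( S_B^{0.1} - S_{B'}^{0.1} \bigr) \Bigl( \frac{1}{S_B} - \frac{1}{S_{B'}} \Bigr) \leq 0. \qedhere
\]
\end{proof}

The potential $T$ does not see bad-events which already hold. Let $N(x)$ be the number of $B \in \cB$ with $w_B(x) = 1$. It is constant on each face.

\begin{proposition}
\label{N-prop}
The function $100 T + 3N$ is lower semicontinuous and satisfies $\cL (100 T + 3N) \leq -5T$.
\end{proposition}
\begin{proof}
For the first claim, consider the function $100 T_B + 3 \cdot \mathbf 1[w_B = 1]$ for a single $B$. Semicontinuity needs checking only at points where $w_B = 1$, and there the value is $3$. At a nearby point, either $w_B = 1$ again or $1/2 \leq w_B < 1$. In the second case $B$ is active, and (\ref{S-lower}) gives $100 T_B \geq 50 \cdot 8^{-0.1} > 3$.

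For the second claim, note that rounding $v$ can make $B$ newly hold only if $B$ is active and $v$ is its only free vertex. This happens with probability $w_B$. In that case $w_B u_B(v) = 1/2$, so (\ref{S-lower}) gives $S_B \geq u_B(v)/2 \geq 1/4$, and hence $w_B \leq 2 T_B$. Thus $\cL N \leq \frac52 T$. By Theorem~\ref{T-thm},
\[
\cL (100 T + 3N) \leq -\tfrac{25}{2} T + \tfrac{15}{2} T = -5 T. \qedhere
\]
\end{proof}

\section{The distribution bound}
\label{dist-sec}
Fix a probability distribution $\nu$ on the set of all monochromatic events, and define
$$
\ell(x) = \sum_E \nu_E \, 2^{|E|} \, w_E(x).
$$
This function is multilinear and non-negative, with $\ell(0) = 1$. By Proposition~\ref{product-prop}, it satisfies $\cL \ell \leq 0$. Our goal is a coloring $\chi$ which avoids $\cB$ and has $\ell(\chi) \leq 1 + \epsilon$.

At the origin, $T$ can be huge if long bad-events overlap heavily. In Appendix~\ref{start-app}, we find a better starting point.
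\begin{proposition}
\label{start-prop}
Let $K = 6 n^{1/22} / \epsilon$. There is a point $x_0 \in \{-1,0,1\}^V$ with
$$
\ell(x_0) \leq 1 + \epsilon/2, \qquad Y_0(x_0) \leq K/n^2, \qquad T(x_0) \leq 2 K^{1.1} (\ln n)^{0.1}.
$$
\end{proposition}

We next let $T$ decay for time $t_1$, while $Y_t$ guards against the bad-events.
\begin{proposition}
\label{middle-prop}
There is a point of the cube at which $\ell + 100 T + 3N \leq 1 + \epsilon$.
\end{proposition}
\begin{proof}
For $0 \leq t \leq t_1$, define
$$
f_t = \ell + 100 \, e^{(t - t_1)/8} \, T + 3 Y_t, \qquad \qquad m(t) = \min_x f_t(x).
$$
The minimum is attained since $f_t$ is lower semicontinuous. Proposition~\ref{Y-prop} and Theorem~\ref{T-thm} give $\partial_t f_t + \cL f_t \leq 0$ at every point.

The derivative $\partial_t f_t(x)$ is bounded uniformly in $t$ and $x$, so $m$ is Lipschitz. Let $t \in (0,t_1)$ be a time at which $m$ is differentiable, and let $x$ minimize $f_t$. We have $m(t') \leq f_{t'}(x)$ for all $t'$, with equality at $t' = t$. So, by Proposition~\ref{min-prop},
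$$
m'(t) = \partial_t f_t(x) \leq - \cL f_t \leq 0.
$$
It follows that $m(t_1) \leq m(0) \leq f_0(x_0)$.

Since $8 \lambda = 10 + \pi^2$, we have $e^{-t_1/8} = (2 \beta)^{1/(10 + \pi^2)}$. Proposition~\ref{start-prop} then gives
$$
f_0(x_0) \leq 1 + \frac{\epsilon}{2} + 200 \Bigl( \frac{6 \ln n}{n} \Bigr)^{1/(10 + \pi^2)} K^{1.1} (\ln n)^{0.1} + \frac{3K}{n^2}.
$$
Here $K^{1.1} = (6/\epsilon)^{1.1} n^{1/20}$ and $10 + \pi^2 < 20$. So the right-hand side is at most $1 + \epsilon$ for large $n$.

Finally, a bad-event with $w_B = 1$ contributes $1$ to $Y_{t_1}$. Hence $\ell + 100 T + 3N \leq f_{t_1}$ everywhere, and a minimizer of $f_{t_1}$ is the required point.
\end{proof}

\begin{proposition}
\label{end-prop}
There is a coloring $\chi$ which avoids $\cB$ and has $\ell(\chi) \leq 1 + \epsilon$.
\end{proposition}
\begin{proof}
By Proposition~\ref{N-prop}, the function $f = \ell + 100 T + 3N$ attains its minimum at some point $x$. By Proposition~\ref{middle-prop}, we have $f(x) \leq 1 + \epsilon < 3$. So $N(x) = 0$ and $\ell(x) \leq 1 + \epsilon$.

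Propositions~\ref{min-prop} and \ref{N-prop} give $0 \leq \cL f \leq -5 T(x)$. So $T(x) = 0$, which means that no bad-event is active. An inactive bad-event has weight $0$ or $1$, and so $w_B(x) = 0$ for all $B \in \cB$.

Now round the free vertices independently. The resulting coloring always avoids $\cB$, and the expected value of $\ell$ is $\ell(x)$. Some outcome therefore has $\ell(\chi) \leq 1 + \epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dist-thm}]
Consider the finite zero-sum game in which one player picks a coloring $\chi$ avoiding $\cB$, the other picks a monochromatic event $E$, and the first player pays $2^{|E|}$ if $E$ holds for $\chi$. Proposition~\ref{end-prop} shows that every mixed strategy $\nu$ of the second player has a reply with expected payment at most $1 + \epsilon$; note that the required size of $n$ does not depend on $\nu$. By the minimax theorem, there is a distribution on colorings avoiding $\cB$ with $2^{|E|} \Pr(E) \leq 1 + \epsilon$ for all $E$.
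\end{proof}

\section{Non-uniform hypergraphs}
\label{app-sec}
\begin{proof}[Proof of Theorem~\ref{main-thm}]
For each edge $e$ of $H$, take the two bad-events $(e,1)$ and $(e,-1)$. Then $\sum_B 2^{-|B|} = q(H)$, and Theorem~\ref{dist-thm} with $\epsilon = 1$ gives a proper coloring. Thus $g(n) \geq n^{1/22}$ for large $n$, while $g(n) = O(n^2)$ by \cite{erdos64}.
\end{proof}

The distribution bound also gives global information about the coloring, through the standard argument for negatively correlated variables \cite{panconesi}.
\begin{corollary}
For the random coloring $\chi$ of Theorem~\ref{dist-thm}, any non-empty $U \subseteq V$ and any $a > 0$, we have
$$
\Pr \Bigl( \Bigl| \sum_{v \in U} \chi_v \Bigr| \geq a \sqrt{|U|} \Bigr) \leq 2 (1 + \epsilon) e^{-a^2/2}.
$$
In particular, a hypergraph as in Theorem~\ref{main-thm} has a proper coloring whose two color classes differ in size by less than $2 \sqrt{|V|}$.
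\end{corollary}
\begin{proof}
For $\theta > 0$ we have $e^{\theta \chi_v} = e^{-\theta} \bigl( 1 + (e^{2\theta} - 1) \mathbf 1[\chi_v = 1] \bigr)$. The product over $v \in U$ expands into a non-negative combination of the constant $1$ and indicators of monochromatic events. So
$$
\bE \, e^{\theta \sum_{v \in U} \chi_v} \leq (1 + \epsilon) (\cosh \theta)^{|U|} \leq (1+\epsilon) e^{\theta^2 |U| / 2}.
$$
Markov's inequality with $\theta = a / \sqrt{|U|}$ bounds the upper tail, and the lower tail is symmetric. For the last claim, take $U = V$, $a = 2$ and $\epsilon = 1$, and note that $4 e^{-2} < 1$.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{start-prop}}
\label{start-app}
Write $k = n^{1/22}$ and $\Phi = \sum_{B \in \cB} w_B$. In this section we only consider points of $\{-1,0,1\}^V$. At such a point $u_B(v) = 1$ for every active $B$ and free $v \in B$. Also
$$
Y_0 = \sum_{B \in \cB} w_B (1 - \beta)^{j_B},
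$$
where $j_B$ is the number of free vertices of $B$.

Choose $x_0 \in \{-1,0,1\}^V$ to minimize
$$
f = \ell + \frac{\epsilon}{4k} \bigl( \Phi + n^2 Y_0 \bigr).
$$
At the origin, we have $\Phi \leq k$ and $Y_0 \leq k (1 - \beta)^n \leq k n^{-3}$. So $f(x_0) \leq f(0) \leq 1 + \epsilon/2 \leq 3/2$. From now on, all quantities are evaluated at $x_0$. We obtain
\begin{equation}
\label{start-bounds}
\ell \leq 1 + \epsilon/2, \qquad \qquad \Phi + n^2 Y_0 \leq K.
\end{equation}
This gives the first two claims, and it remains to bound $T$.

For distinct free vertices $v, v'$, define
$$
C_{v v'} = \sum_{B \in \cB : \, v, v' \in B} w_B, \qquad \qquad c_v = 2 \beta n^2 \sum_{B \in \cB : \, v \in B} w_B (1-\beta)^{j_B}.
$$
Suppose we set the coordinates $v, v'$ to $(1,-1)$ or $(-1,1)$, each with probability $1/2$. The weight of a monochromatic event containing both vertices drops to zero, and every other weight keeps its expected value. So, in expectation, $\ell$ does not increase and $\Phi$ decreases by $C_{v v'}$. A summand of $Y_0$ which involves exactly one of $v, v'$ is multiplied in expectation by $(1-\beta)^{-1} \leq 1 + 2\beta$, and no other summand increases. So $n^2 Y_0$ increases by at most $c_v + c_{v'}$ in expectation. By minimality of $x_0$, we conclude that
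\begin{equation}
\label{cover}
C_{v v'} \leq c_v + c_{v'}.
\end{equation}

We next bound the sum of the $c_v$. Let $a_B = n^2 (1 - \beta)^{j_B}$. Then $\beta j_B \leq 2 \ln n + \ln(1/a_B)$, and $a_B \ln (1/a_B) \leq 1$. By (\ref{start-bounds}),
\begin{equation}
\label{cover-sum}
\sum_{v \in F} c_v = 2 \sum_{B \in \cB} w_B a_B \beta j_B \leq 4 (\ln n) \, n^2 Y_0 + 2 \Phi \leq 4 K \ln n.
\end{equation}

Fix a sign $s$. All loads $L_v^s$ are at most $\Phi \leq K$. For each $D \in \{K, K/2, K/4, \dots\}$, let $U_D$ be the set of free vertices with $D/2 < L_v^s \leq D$, and let $c(U_D) = \sum_{v \in U_D} c_v$. Suppose that $U_D \neq \emptyset$. Writing $i_B = |B \cap U_D|$, define
$$
\tau = \sum_{B \in \mathcal A^s} w_B i_B = \sum_{v \in U_D} L_v^s > |U_D| \, D / 2.
$$
By the Cauchy-Schwarz inequality and (\ref{cover}),
$$
\frac{\tau^2}{K} \leq \sum_{B \in \mathcal A^s} w_B i_B^2 \leq \tau + \sum_{\substack{v, v' \in U_D \\ v \neq v'}} C_{v v'} \leq \tau + 2 |U_D| \, c(U_D) \leq \tau \Bigl( 1 + \frac{4 c(U_D)}{D} \Bigr).
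$$
Hence $\sum_{v \in U_D} (L_v^s)^2 \leq D \tau \leq K (D + 4 c(U_D))$. Summing over $D$ and using (\ref{cover-sum}) gives
$$
\sum_{v \in F} (L_v^s)^2 \leq K (2K + 16 K \ln n) \leq 18 K^2 \ln n.
$$

Finally, $\sum_{B \in \cB} P_B = \sum_{s} \sum_{v \in F} (L_v^s)^2 \leq 36 K^2 \ln n$. By H\"{o}lder's inequality,
$$
T \leq \Phi^{0.9} \Bigl( \sum_{B \in \cB} P_B \Bigr)^{0.1} \leq K^{0.9} (36 K^2 \ln n)^{0.1} \leq 2 K^{1.1} (\ln n)^{0.1}.
$$
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ageev} Ageev, A., Sviridenko, M.: Pipage rounding: a new method of constructing algorithms with proven performance guarantee. Journal of Combinatorial Optimization 8 (2004)

\bibitem{bansal} Bansal, N.: Constructive algorithms for discrepancy minimization. Proc. 51st IEEE Symposium on Foundations of Computer Science (2010)

\bibitem{beck} Beck, J.: On 3-chromatic hypergraphs. Discrete Mathematics 24 (1978)

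\bibitem{cherkashin-kozik} Cherkashin, D., Kozik, J.: A note on random greedy coloring of uniform hypergraphs. Random Structures \& Algorithms 47 (2015)

\bibitem{dgk} Duraj, L., Gutowski, G., Kozik, J.: A note on two-colorability of nonuniform hypergraphs. Proc. 45th International Colloquium on Automata, Languages, and Programming (2018)

\bibitem{erdos63} Erd\H{o}s, P.: On a combinatorial problem. Nordisk Matematisk Tidskrift 11 (1963)

\bibitem{erdos64} Erd\H{o}s, P.: On a combinatorial problem II. Acta Mathematica Academiae Scientiarum Hungaricae 15 (1964)

\bibitem{erdos-lovasz} Erd\H{o}s, P., Lov\'{a}sz, L.: Problems and results on 3-chromatic hypergraphs and some related questions. In: Infinite and Finite Sets, North-Holland (1975)

\bibitem{erdos-selfridge} Erd\H{o}s, P., Selfridge, J.: On a combinatorial game. Journal of Combinatorial Theory, Series A 14 (1973)

\bibitem{hss} Haeupler, B., Saha, B., Srinivasan, A.: New constructive aspects of the Lov\'{a}sz Local Lemma. Journal of the ACM 58 (2011)

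\bibitem{harris} Harris, D.: New bounds for the Moser-Tardos distribution. arXiv:1610.09653 (2016)

\bibitem{lovett-meka} Lovett, S., Meka, R.: Constructive discrepancy minimization by walking on the edges. SIAM Journal on Computing 44 (2015)

\bibitem{moser-tardos} Moser, R., Tardos, G.: A constructive proof of the general Lov\'{a}sz Local Lemma. Journal of the ACM 57 (2010)

\bibitem{panconesi} Panconesi, A., Srinivasan, A.: Randomized distributed edge coloring via an extension of the Chernoff-Hoeffding bounds. SIAM Journal on Computing 26 (1997)

\bibitem{rs00} Radhakrishnan, J., Srinivasan, A.: Improved bounds and algorithms for hypergraph 2-coloring. Random Structures \& Algorithms 16 (2000)

\bibitem{rs21} Radhakrishnan, J., Srinivasan, A.: Property B: two-coloring non-uniform hypergraphs. Proc. 41st Conference on Foundations of Software Technology and Theoretical Computer Science (2021)

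\bibitem{shabanov} Shabanov, D.: Around Erd\H{o}s-Lov\'{a}sz problem on colorings of non-uniform hypergraphs. Discrete Mathematics 338 (2015)

\bibitem{srinivasan} Srinivasan, A.: Distributions on level-sets with applications to approximation algorithms. Proc. 42nd IEEE Symposium on Foundations of Computer Science (2001)

\end{thebibliography}

\end{document}
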